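# Persistence barcodes over all fields in matrix multiplication time, and over one field faster

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a simplicial filtration with $N$ simplices, we compute the barcodes over all fields simultaneously in $O(N^{\omega+\varepsilon})$ bit operations, without factoring integers. The best previous bound was cubic, in a model where rational arithmetic and integer factorization have unit cost. For a single field we improve the matrix multiplication bound of 2011, whatever the value of $\omega>2$. With current estimates, our running time is $O(N^{2.172})$. Without fast matrix multiplication it is $N^{5/2+o(1)}$. Both algorithms are randomized.

## 1. Introduction

A filtration is a list of simplices $\sigma_1,\dots,\sigma_N$, faces first, with nondecreasing entry times in $\{1,\dots,N\}$. Several simplices may enter together. Its barcode, taken in all degrees, depends only on the characteristic of the coefficient field. We count bit operations on a random access machine.

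Let $\omega(a,b,c)$ be the exponent for multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix, and let $\omega=\omega(1,1,1)$. Recent preprints prove $\omega\le 9/4$ [23, 1]. Following Uznański, [1, Theorem 1.2] gives over every field
$$\omega(\kappa,1,\kappa)\le(1+\kappa/2)^2\qquad(0<\kappa\le1).\tag{1}$$
We use these results only to obtain numerical exponents.

### Previous results

**All fields.** Boissonnat and Maria [5] compute barcodes for a prescribed list of primes. Obayashi and Yoshiwaki [22] and Luo and Henselman-Petrusek [18] test whether the barcode depends on the field.

The best bound for all fields is due to Dey and Tinarrage [11]. In dimension $\ell$ they use $O(N^3\log(\ell+1))$ arithmetic operations, with a further factor $\log N$ to decide field independence. An operation on rationals counts as one step, and so does factoring an integer. The numbers can have $\Omega(N)$ bits, so the bound translates into roughly $N^4$ bit operations even if factoring is free.

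**One field.** The standard algorithm [15] is cubic. Milosavljević, Morozov and Skraba [19] reached matrix multiplication time in 2011. To my knowledge this is still the best general bound; see [20] and the survey [2, §7]. Chen and Kerber [8] and Casacuberta and Kyng [7] use sparse linear algebra, but their bounds are at least quadratic per reported bar.

### New results

**Theorem 1.** For every $\varepsilon>0$ there is an algorithm that uses $O(N^{\omega+\varepsilon})$ bit operations and, with probability at least $1-1/N$, outputs

- the barcode over $\mathbb Q$,
- pairwise coprime integers $q_1,\dots,q_s>1$, and
- for each $q_i$, a nontrivial modification of the rational barcode, given by lists of bars to delete and insert,

with the following property. In a prime characteristic dividing $q_i$, the barcode is the $i$th modification. In every other characteristic, it is the rational barcode. In particular, the barcode is independent of the field exactly when $s=0$.

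Listing the exceptional primes themselves is as hard as factoring, because there are 2-complexes with $O(\log M)$ simplices and torsion $\mathbb Z/M$ [21]. Theorem 1 finds every barcode that occurs, and a divisibility test then selects the one for any given prime.

**Theorem 2.** Fix a field, and let $\kappa\in(0,1]$ satisfy $\omega(\kappa,1,\kappa)\le2$ over that field. For every $\varepsilon>0$, the barcode can be computed with probability at least $1-1/N$ in $O(N^{3-\kappa+\varepsilon})$ bit operations. With schoolbook matrix multiplication, it can be computed in $N^{5/2+o(1)}$ time and $N^{3/2+o(1)}$ memory.

Cutting the product into square blocks shows that $\kappa=1/(\omega-1)$ is allowed. This gives the exponent
$$3-\frac1{\omega-1}=\omega-\frac{(\omega-2)^2}{\omega-1},$$
which is less than $\omega$ unless $\omega=2$. By (1) we may take $\kappa=2\sqrt2-2$, which gives $5-2\sqrt2<2.172$.

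| Problem | Previous bound | This paper |
|---|---|---|
| All fields | about $N^4$, plus factoring | $N^{2.25+\varepsilon}$ |
| One field | $N^{2.25+\varepsilon}$ | $N^{2.172}$ |
| One field, schoolbook matrix multiplication | $N^3$ | $N^{2.5+o(1)}$ |

The earlier bounds in this table are deterministic. Our algorithms are Monte Carlo, and they do not return representative cycles.

### Method

The obstacle to Theorem 1 is the size of the numbers. A $k\times k$ Schur complement of the boundary matrix can occupy about $k^2N$ bits, and it is undefined modulo the primes dividing its denominators. Proposition 7 replaces it by an integer linear system of about $kN$ bits that is correct modulo every prime. Lemma 8 lets different primes use different pivots inside one such system. A single recursion then serves all primes.

Several ingredients are known. Lemma 3 for prime moduli is in [11]. Treating composite moduli as primes is the principle of dynamic evaluation [10]. Splitting long coefficients into digits is partial linearization [4]. The recursion resembles Eppstein's offline contraction and deletion [16].

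Theorem 2 combines blocked Schur complements [19, 20], the Krylov–Hankel factorization of an inverse [26, 13], and binary search with random row combinations in the spirit of [25].

## 2. Pivot sets

Let $A\in\mathrm{GL}_n(\mathbb Z)$, and let $R$ be a field or $\mathbb Z/r$ with $r\ge2$. Let $G_c\subseteq R^n$ be the span of the first $c$ columns of $A$. Define the ideals
$$I(i,c)=\{y_i: y\in G_c,\ y_1=\dots=y_{i-1}=0\}.$$
We say that $G_c$ *has pivot set* $P$ if $I(i,c)=R$ for $i\in P$ and $I(i,c)=0$ for $i\notin P$.

Over a field the pivot set always exists. It consists of the rows of $A[:,1..c]$ that are independent of the rows above them. Over $\mathbb Z/r$ it need not exist. When it does, it has $c$ elements, since $r^c=|G_c|=\prod_i|I(i,c)|$. Pivot sets increase with $c$. We write $P_c(0)$ for the pivot set over $\mathbb Q$.

For a filtration, let $M$ be the integral boundary matrix with its rows reversed, and take
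$$A=\begin{pmatrix}M&I\\ I&0\end{pmatrix}\in \mathrm{GL}_{2N}(\mathbb Z).\tag{2}$$
Over a field, the standard reduction preserves the span of each initial segment of columns, and its nonzero columns have their lowest nonzero entries in distinct rows. Hence $\sigma_i$ is paired with a later $\sigma_j$ exactly when $N+1-i\in P_j\setminus P_{j-1}$. These pairs determine the barcode, so it suffices to compute pivot sets.

Put $\Delta_c=|\det A[P_c(0),1..c]|$, a positive integer.

**Lemma 3.** If $G_c$ has pivot set $P$ over $\mathbb Z/r$, then $r^{|P_c(0)\setminus P|}$ divides $\Delta_c$.

*Proof.* Unimodular column operations bring $A[:,1..c]$ to echelon form, with leading entries $\delta_i$ in the rows $i\in P_c(0)$. Then $\Delta_c=\prod|\delta_i|$. Since $\delta_i\bmod r$ lies in $I(i,c)$, we have $r\mid\delta_i$ whenever $i\notin P$. ∎

**Lemma 4.** Let $a\le c\le b$, and suppose $G_a,G_b$ have pivot sets $P_a,P_b$. Then $I(i,c)=R$ for $i\in P_a$, and $I(i,c)=0$ for $i\notin P_b$. For $i\in P_b\setminus P_a$,
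$$I(i,c)=\{y_i:\ y\in G_c,\ y_l=0\text{ for all }l\in P_a\text{ and all }l\in P_b\text{ with }l<i\}.$$

*Proof.* The first two statements follow from $G_a\subseteq G_c\subseteq G_b$.

Let $y\in G_c$ vanish above row $i$. Clear its entries in the rows $l\in P_a$ with $l>i$, in increasing order, using vectors of $G_a$ with leading entry $1$ in row $l$. This leaves $y_1,\dots,y_i$ unchanged and proves $\subseteq$.

Conversely, the first nonzero entry of a vector in $G_b$ lies in a row of $P_b$. So every $y$ on the right side vanishes above row $i$. ∎

## 3. Compressing integer linear systems

### Conventions and tools

Fix a constant $\tau$ with $\omega<\tau\le3$, where $\omega$ is taken in characteristic zero. In Sections 3 and 4, all dimensions and bit lengths are polynomial in a parameter $h$. The notation $\tilde O$ hides factors $h^{o(1)}$. "With high probability" (whp) means with failure probability at most $h^{-C}$, for a constant $C$ as large as we wish. We use the following results.

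**(T1)** Integer arithmetic, gcds and Chinese remaindering take nearly linear time [17]. Consider $m\times m$ matrices with $\beta$-bit entries. In time $\tilde O(m^\tau\beta)$ one can multiply them, or invert one modulo a $\beta$-bit power of an $O(\log h)$-bit prime not dividing its determinant. In the same time, elimination modulo a random $O(\log h)$-bit prime finds the rank and a maximal nonsingular submatrix whp.

**(T2)** (Birmpilis, Labahn and Storjohann [4, §9].) Let $E$ be a nonsingular $m\times m$ integer matrix with $\beta$-bit entries. A Las Vegas algorithm computes, in time $\tilde O(m^\tau\beta)$, its invariant factors $s_1\mid\dots\mid s_m$ and integer vectors $u_i,v_i$ with entries in $[0,s_i)$ such that
$$E^{-1}-\sum_i v_iu_i^{\mathsf T}/s_i\quad\text{is an integer matrix.}$$

**(T3)** (Bernstein [3].) Given positive integers, one can compute a *coprime base* in time nearly linear in their total length. This is a set of pairwise coprime integers greater than $1$, with an expression of each input as a product of their powers.

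**(T4)** The invariant factors of any integer matrix with at most $m$ rows and columns and $\beta$-bit entries can be computed in time $\tilde O(m^{O(1)}\beta)$ [24].

A *system* is a finite set of homogeneous linear equations with integer coefficients. Some unknowns are called *terminals*, and the others are *hidden*. The *size* of a system is its number of equations and unknowns. Its *value modulo $r$* is the projection to the terminals of its solution set over $\mathbb Z/r$.

For a set $\mathcal N$ of integers, a modulus $r\ge2$ is *$\mathcal N$-clean* if each member of $\mathcal N$ is zero or a unit in $\mathbb Z/r$. Primes are always clean. We need composite moduli too, because Lemma 3 will be applied to integers that we cannot factor.

### Two preliminary lemmas

The first lemma is of a standard type; compare [14].

**Lemma 5.** There are $K=h^{O(1)}$ and $\lambda=O(\log h)$ with the following property. Let $E$ be an integer matrix of rank at most $\rho$. Let $G$ have $\rho+\lambda$ rows and independent uniform entries in $\{1,\dots,K\}$. Then whp the rows of $GE$ and of $E$ generate the same lattice.

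*Proof.* We may assume the rank is exactly $\rho\ge1$. Identify the row lattice with $\mathbb Z^\rho$, and let $w_1,w_2,\dots$ be the rows of $GE$. For each prime $p$, the rows of $E$ span $\mathbb F_p^\rho$. So $w_j$ lies in a given proper subspace of $\mathbb F_p^\rho$ with probability at most $1/p+1/K$. We must show that the $w_j$ span $\mathbb F_p^\rho$ for all $p$.

For $p\le K/\rho$, a union bound over hyperplanes bounds the failure probability by
$$p^\rho(1/p+1/K)^{\rho+\lambda}\le e\,(3/4)^\lambda.$$
The sum over these primes is small enough when $\lambda$ is a large multiple of $\log K$.

Now consider $p>K/\rho$. Except with probability $\rho/K$, the vectors $w_1,\dots,w_\rho$ are independent over $\mathbb Q$. Condition on $\mathbb Q$-independent $w_1,\dots,w_j$, where $j\le\rho$. The primes modulo which they are dependent divide a fixed nonzero minor of $GE$. There are $h^{O(1)}\log K$ such primes. For each of them that exceeds $K/\rho$, the next vector lies in the current span modulo $p$ with probability at most $(\rho+1)/K$.

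If $K$ is a large power of $h$, whp this never happens. Then, for every $p>K/\rho$, at most one of $w_1,\dots,w_{\rho+1}$ depends on its predecessors modulo $p$. So these vectors span. ∎

A *realization* $(E,B,C,D)$ is the system $Ey=Bx$, $z=Cy+Dx$, with terminals $x,z$ of length $k$ and with $E$ nonsingular. Associate to it the rational matrix $W=D+CE^{-1}B$, the finite group $T=\operatorname{coker}E$, and the homomorphisms
$$\mathsf b:\mathbb Z^k\to T,\quad x\mapsto[Bx],\qquad\qquad \mathsf c:T\to(\mathbb Q/\mathbb Z)^k,\quad [t]\mapsto CE^{-1}t.$$

**Lemma 6.** For every $r$, the value of a realization modulo $r$ depends only on $W$ and the isomorphism class of $(T,\mathsf b,\mathsf c)$.

*Proof.* Lift $x,z$ to integer vectors. They lie in the value exactly when there are integer vectors $y,t$ with $Ey=Bx+rt$ and $z\equiv Cy+Dx\pmod r$. In that case $Cy+Dx=Wx+rCE^{-1}t$. So the condition is that some $\theta\in T$ satisfies
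$$\mathsf b(x)+r\theta=0,\qquad (z-Wx)/r\equiv\mathsf c(\theta)\pmod{\mathbb Z^k}.\qquad∎$$

### Compression

**Proposition 7.** Consider a system of size $m$, with $k\ge1$ terminals and $\beta$-bit coefficients. In time $\tilde O(m^{\tau+1}\beta/k)$ one can compute

- a system of size $\tilde O(k)$ with $\tilde O(m\beta/k)$-bit coefficients, and
- a set $\mathcal N$ of positive integers of total length $\tilde O(m\beta)$,

such that whp the two systems have the same value modulo every $\mathcal N$-clean $r$.

*Proof.* We may introduce $O(k+\lambda)$ extra terminals and, at the end, hide them or set them to zero.

**Step 1: remove degeneracy.** Write the system as $E_0x+E_1y=0$, with $y$ hidden, and let $\rho=\operatorname{rank}E_1$. The value depends on $E_1$ only through its column lattice. By Lemma 5 we may therefore assume that $E_1$ has $\rho+\lambda$ columns. The value also depends only on the row lattice of $(E_0\ E_1)$. So we may assume that there are $\rho+k+\lambda$ equations. The rank of $E_1$ is still $\rho$.

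Choose a nonsingular $\rho\times\rho$ submatrix of $E_1$. Make the $\lambda$ hidden unknowns outside it terminals. In each of the $k+\lambda$ equations outside it, replace the right side $0$ by a new terminal.

The system now reads $Fw=0$ with terminals $Jw$, where $J$ selects $k_1=2k+2\lambda$ coordinates. Over $\mathbb Q$, the rows of $F$ are independent, and $Fw=0$, $Jw=0$ together imply $w=0$.

**Step 2: obtain a realization with $\|W\|\le1$.** Consider the least-squares equations
$$J^{\mathsf T}Jw+F^{\mathsf T}u=J^{\mathsf T}x,\qquad Fw=0,\qquad z=Jw.$$
Over any ring, the possible vectors $z$ are exactly the $Jw$ with $Fw=0$, since we can take $u=0$ and $x=Jw$. So it suffices to compress this system, with terminals $x,z$. It has the form $(E,B,C,0)$, where
$$E=\begin{pmatrix}J^{\mathsf T}J&F^{\mathsf T}\\F&0\end{pmatrix},\qquad C=(J\ \ 0),\qquad B=C^{\mathsf T}.$$

Over $\mathbb Q$, multiplying the first equation by $w^{\mathsf T}$ gives $\|z\|^2=\langle z,x\rangle$. If $x=0$, then $z=0$, hence $w=0$, hence $u=0$. Thus $E$ is nonsingular. The same identity gives $\|z\|\le\|x\|$, so all entries of $W$ lie in $[-1,1]$. The dimension of $E$ is $m_1=\tilde O(m)$, and its entries have $\tilde O(\beta)$ bits.

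**Step 3: split into cyclic blocks.** Apply (T2). Let $b_i=u_i^{\mathsf T}B$ and $c_i=Cv_i$. These are a row and a column with entries in $[0,s_i)$.

The map $t\mapsto E^{-1}t\bmod\mathbb Z^{m_1}$ has kernel $E\mathbb Z^{m_1}$, so its image has order $\prod s_i$. By (T2) it factors through the map $t\mapsto(u_i^{\mathsf T}t)_i\in\bigoplus\mathbb Z/s_i$. Counting orders shows that the latter induces an isomorphism $T\cong\bigoplus\mathbb Z/s_i$. Under this isomorphism,
$$\mathsf b(x)=(b_ix)_i,\qquad \mathsf c\big((t_i)_i\big)=\sum_i t_ic_i/s_i.\tag{3}$$

Choose $X=2^\gamma$ with $X\ge8m_1$, $X^k>|\det E|$ and $\gamma=\tilde O(m\beta/k)$. Let $\ell_i\le k$ be the number of base-$X$ digits of $s_i$. Then
$$\sum_{s_i\ge X}\ell_i\le\sum_{s_i\ge X}2\log_Xs_i\le2k.\tag{4}$$

For each $i$, with $e_0,\dots,e_{\ell_i-1}$ the standard basis, define three matrices.

- $E_i$ is $\ell_i\times\ell_i$. Its columns are $Xe_j-e_{j+1}$ for $0\le j<\ell_i-1$, and the digit vector of $s_i$. Thus $e_j\mapsto X^j$ identifies $\operatorname{coker}E_i$ with $\mathbb Z/s_i$.
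- $B_i$ has as its columns the digit vectors of the entries of $b_i$.
- $C_i=\Phi_iE_i$, where column $j$ of $\Phi_i$ is the entrywise fractional part of $X^jc_i/s_i$, for $0\le j<\ell_i$.

Each column of $E_i$ maps to zero in $\mathbb Z/s_i$, so $C_i$ is integral. Its entries have absolute value at most $(\ell_i+1)X$. The first $\ell_i+2$ digits of $c_i/s_i$ give $\Phi_i$ with error at most $X^{-3}$. Multiplying this approximation by the sparse matrix $E_i$ and rounding gives $C_i$ exactly, in time $\tilde O(k\ell_i\gamma)$.

Let $E'=\bigoplus E_i$. Stack the $B_i$ to form $B'$, and concatenate the $C_i$ to form $C'$. By construction, $(E',B',C')$ has the group and homomorphisms (3). Both $Wx$ and $C'E'^{-1}B'x$ are therefore congruent to $\mathsf c(\mathsf b(x))$ for integer $x$. Hence
$$D=W-C'E'^{-1}B'$$
is integral. Since $C'E'^{-1}=(\Phi_1\ \cdots\ \Phi_{m_1})$ has entries in $[0,1)$, the entries of $D$ are $O(m_1X)$.

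We can thus compute $D$ modulo an $\tilde O(\gamma)$-bit power of a small prime not dividing $\det E$. By (T1) this takes time $\tilde O(m^\tau\gamma)$. By Lemma 6, we may replace our realization by $(E',B',C',D)$.

**Step 4: merge the small blocks.** By (4), the blocks with $s_i\ge X$ have total dimension $O(k)$, and we keep them. The remaining blocks are scalar. From now on, $i$ ranges over those with $s_i<X$. Their contribution $z'$ to $z$ is described by
$$s_iy_i=b_ix\ \text{ for all } i,\qquad z'=\sum_i c_iy_i.\tag{5}$$
Let $\mathcal N$ be the set of these $s_i$. If it is empty, we are done. Otherwise let $s$ be its largest member, which all the others divide. Let $r$ be $\mathcal N$-clean.

If $s$ is a unit modulo $r$, then (5) defines the same relation between $x$ and $z'$ as
$$sz'=\Big(\sum_i(s/s_i)\,c_ib_i\Big)x.\tag{6}$$

Suppose instead that $r\mid s$. Let $f_i=s/\gcd(s,\ s_i^\gamma\bmod s)$, the largest divisor of $s$ coprime to $s_i$. Let $s_i^+$ be an inverse of $s_i$ modulo $f_i$. If $r\mid s_i$, then $f_i$ is a unit modulo $r$. Otherwise $s_i$ is a unit, so $r\mid f_i$ and $s_i^+$ inverts $s_i$ modulo $r$. Hence (5) defines the same relation as
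$$f_ib_ix=0\ \text{ for all } i,\qquad z'=\Big(\sum_is_i^+c_ib_i\Big)x+\sum_if_ic_it_i,\tag{7}$$
with hidden $t_i$. Apply Lemma 5 to the rows $f_ib_i$ and to the columns $f_ic_i$. This reduces (7) to size $O(k_1)$.

Now multiply the equations (6) by $s$, and add $s$ times a fresh hidden unknown to each equation of the reduced (7). If $s$ is a unit, the first group is equivalent to (6) and the second imposes no condition. If $r\mid s$, the first group imposes no condition and the second is equivalent to (7). So the two groups together can replace (5).

The resulting system has size $\tilde O(k)$ and $\tilde O(\gamma)$-bit coefficients. Every step takes time $\tilde O(m^\tau\gamma)$. ∎

### Permutations that depend on the modulus

**Lemma 8.** Let $\mathcal Q$ be a set of pairwise coprime integers greater than $1$. For $q\in\mathcal Q$, let $\Theta_q$ be a $k\times k$ permutation matrix moving $d(q)\ge1$ coordinates. Suppose $k=O(h)$ and $\sum_q d(q)\log q=O(h)$.

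In time $\tilde O(kh)$ one can construct a system of size $O(k)$, with $O(h/k)$-bit coefficients and terminals $\xi,\xi'$, whose value modulo $r$ is

- $\{\xi'=\Theta_q\xi\}$ if $r$ divides some $q\in\mathcal Q$;
- $\{\xi'=\xi\}$ if $r$ is coprime to every $q\in\mathcal Q$.

*Proof.* Write $\Theta_q-I=\sum_{j\le d(q)}u_{q,j}v_{q,j}^{\mathsf T}$, with one term for each nonzero row. For $j\le k$ let $Q_j=\prod_{d(q)\ge j}q$. Then $\sum_j\log Q_j=O(h)$. Chinese remaindering gives vectors $u_j,v_j$ with entries in $[0,Q_j)$ that reduce to $u_{q,j},v_{q,j}$ modulo each $q\mid Q_j$. Take the equations
$$\xi'=\xi+\sum_ju_jz_j,\qquad Q_jz_j=0,\qquad z_j=v_j^{\mathsf T}\xi+Q_jy_j.$$
If $r\mid Q_j$, the last two say that $z_j=v_j^{\mathsf T}\xi$. If $Q_j$ is a unit, they force $z_j=0$ and impose nothing on $\xi$. So the value is as required.

It remains to shorten the coefficients. Put $X=2^{\lceil h/k\rceil}$, and let $\ell_j$ be the number of base-$X$ digits of $Q_j$. Then $\sum_j\ell_j=O(k)$. Introduce unknowns for $X^az_j$ and $X^ay_j$ with $a<\ell_j$, each defined as $X$ times the previous one. The terms $u_jz_j$, $Q_jz_j$ and $Q_jy_j$ become linear forms with coefficients below $X$. Finally, expand $v_j$ in base $X$ and evaluate $v_j^{\mathsf T}\xi$ by Horner's rule, using $\ell_j$ more unknowns. These substitutions are valid over every ring. ∎

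## 4. Proof of Theorem 1

Let $\mathcal Q$ be a set of pairwise coprime integers greater than $1$. A *table* $S$ over $\mathcal Q$ consists of a default set $S(0)$ and a set $S(q)$ for each $q\in\mathcal Q$. We store the default and list the nonempty differences $S(q)\triangle S(0)$. The *weight* of the table is
$$\sum_q|S(q)\triangle S(0)|\log_2q.$$
A $\mathcal Q$-clean modulus $r$ either divides a unique $q\in\mathcal Q$ or is coprime to all of them. We set $S(r)=S(q)$ or $S(r)=S(0)$ accordingly.

**Theorem 9.** Let $A\in\mathrm{GL}_n(\mathbb Z)$ have $\beta$-bit entries, and put $h=n(\beta+\log_2n)$. For every $\varepsilon>0$, in $O(n^{\omega-1}h^{1+\varepsilon})$ bit operations one can compute a set $\mathcal Q$ and tables $P_0,\dots,P_n$ such that whp, for all $c$,

$(\ast)$ $G_c$ has pivot set $P_c(r)$ over $\mathbb Z/r$ for every $\mathcal Q$-clean $r$.

*Proof.* Fix a large constant $t$. Padding with an identity block, we may assume $n=g^t$ with $g\ge2$. This increases $n$ by at most a constant factor.

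There are $t$ rounds, indexed by $w=n,\,n/g,\dots,g$. Round $w$ starts with tables satisfying $(\ast)$ for all multiples $c$ of $w$, and produces them for all multiples of $w/g$. Initially $\mathcal Q=\emptyset$, $P_0=\emptyset$ and $P_n=\{1,\dots,n\}$.

The default of a table satisfying $(\ast)$ is the pivot set modulo all but finitely many primes, so it is the rational pivot set. Each $q\in\mathcal Q$ is itself $\mathcal Q$-clean. Lemma 3, coprimality and Hadamard's inequality therefore give
$$\operatorname{weight}(P_c)\le2\log_2\Delta_c\le2h.\tag{8}$$
We now describe one round.

**The tree.** Consider the equations $y=Ax$. Each node $v$ of a tree will carry tables $Z_v,T_v$ of disjoint sets of these $2n$ unknowns. The *value of $v$* modulo $r$ is the projection to $T_v(r)$ of the solutions that vanish on $Z_v(r)$.

The top of the tree is the $g$-ary subdivision of $(0,n]$, down to intervals of length $w$. The node $(a,b]$ has
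$$Z=\{x_j:j>b\}\cup\{y_i:i\in P_a\},\qquad T=\{x_j:a<j\le b\}\cup\{y_i:i\in P_b\setminus P_a\}.$$

Now let $(a,b]$ have length $w$, and let $L_u$ be the table of the $u$ smallest elements of $P_b\setminus P_a$. For each multiple $c$ of $w/g$ with $a<c<b$, attach below $(a,b]$ a copy of the $g$-ary subdivision of $(0,w]$, down to length $1$. In this copy, the node $(u,u']$ has
$$Z=\{x_j:j>c\}\cup\{y_i:i\in P_a\cup L_u\},\qquad T=\{y_i:i\in L_{u'}\setminus L_u\}.$$
By Lemma 4, the value of the leaf $(u-1,u]$ is $I(i,c)$, where $i$ is the $u$th element of $P_b(r)\setminus P_a(r)$.

The tree has four properties.

1. The sizes of $Z_v(r)$ and $T_v(r)$ do not depend on $r$. Write $k_v=|T_v|$.
2. For a child $v'$ of $v$, we have $Z_v\subseteq Z_{v'}$, $\ Z_{v'}\cup T_{v'}\subseteq Z_v\cup T_v$, and $k_v\le gk_{v'}$.
3. The depth is $t+1$. All nodes at one depth have the same $k_v=k$, and there are $O(gn/k)$ of them.
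4. All the tables have weight $O(h)$.

The first three are immediate. For the fourth, use (8) and the following observation. Let $U_u,U'_u$ be the $u$ smallest elements of sets $U,U'$, with $\max U_u\le\max U'_u$. Then $U_u\setminus U'_u\subseteq U\setminus U'$, so $|U_u\triangle U'_u|\le2|U\triangle U'|$.

**A small system for each node.** Going down the tree, we construct for each node $v$:

- a system $\Sigma_v$ of size $\tilde O(k_v)$, with $\tilde O(h/k_v)$-bit coefficients and terminals indexed by $T_v(0)$;
- bijections $\varphi_{v,q}:T_v(0)\to T_v(q)$ with $\sum_q\#\{e:\varphi_{v,q}(e)\ne e\}\log q=O(h)$.

We collect in a set $\mathcal N$ all integers returned by Proposition 7. The invariant is that $\Sigma_v$ and $v$ have the same value modulo every $(\mathcal Q\cup\mathcal N)$-clean $r$. Here terminal $e$ stands for $\varphi_{v,q}(e)$ if $r\mid q$, and for $e$ itself if $r$ is coprime to all $q$. At the root we take $y=Ax$ and identity maps.

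Let $v'$ be a child of $v$. Give each $e\in T_v(0)$ a *default color*, according to whether $e$ lies in $Z_{v'}(0)$, in $T_{v'}(0)$, or in neither. Give it a *$q$-color*, according to whether $\varphi_{v,q}(e)$ lies in $Z_{v'}(q)$, in $T_{v'}(q)$, or in neither.

By properties 1 and 2, the two colorings have the same class sizes. So there is a permutation $\theta_q$, moving only points where the colorings differ, such that the $q$-color of $\theta_q(e)$ is the default color of $e$. The colorings can differ only where $\varphi_{v,q}(e)\ne e$, or at points of $Z_{v'}(q)\triangle Z_{v'}(0)$ or $T_{v'}(q)\triangle T_{v'}(0)$. By property 4, the nonidentity $\theta_q$ satisfy the hypothesis of Lemma 8.

Attach the system of Lemma 8 to $\Sigma_v$, so that $\xi'_e=\xi_{\theta_q(e)}$ when $r\mid q$. Set $\xi'_e=0$ for $e\in T_v(0)\cap Z_{v'}(0)$. Keep the $\xi'_e$ with $e\in T_{v'}(0)$ as terminals, and hide everything else. Let $\varphi_{v',q}$ be the restriction of $\varphi_{v,q}\circ\theta_q$ to $T_{v'}(0)$. This system has the value of $v'$. Compress it by Proposition 7 to obtain $\Sigma_{v'}$.

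The depth is constant, so the bounds on sizes, coefficients and bijections persist down the tree.

Only $O(h)$ moduli $q$ are involved at a node, so the bookkeeping and Lemma 8 cost $\tilde O(k_vh)$. Compression costs
$$\tilde O(k_v^{\tau}h/k_{v'})=\tilde O(g^{\tau}k_{v'}^{\tau-1}h).$$
By property 3, the whole tree costs $\tilde O(g^4n^{\tau-1}h)$.

**Reading the leaves.** At a leaf, let $F$ be the coefficient matrix of $\Sigma_v$, and let $F'$ be $F$ without the terminal's column. The value is an ideal of $\mathbb Z/r$ with $|\ker F|/|\ker F'|$ elements. Compute the nonzero invariant factors of $F$ and $F'$ by (T4), in time $\tilde O(h)$, and add them to $\mathcal N$.

For clean $r$, each kernel has $r^\nu$ elements. Here $\nu$ is the number of columns minus the number of invariant factors that are units modulo $r$. So the ideal is $0$ or $\mathbb Z/r$. Which case holds depends only on which invariant factors $r$ divides.

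**Updating the tables.** There are $O(gn)$ nodes, so $\mathcal N$ has total length $\tilde O(gnh)$. The same bound holds for $\mathcal Q$, which comes from boundedly many earlier rounds. Use (T3) to compute a coprime base $\mathcal Q'$ of $\mathcal Q\cup\mathcal N$.

Every $\mathcal Q'$-clean $r$ is $(\mathcal Q\cup\mathcal N)$-clean. If $r\mid q\in\mathcal Q'$, then $r$ and $q$ divide the same members of $\mathcal Q\cup\mathcal N$. If $r$ is coprime to $\mathcal Q'$, it divides none of them. By Lemma 4, the leaves therefore determine tables $P_c$ over $\mathcal Q'$ that satisfy $(\ast)$.

To write down $P_c$, first compute its default. By (8), only $O(h)$ elements of $\mathcal Q'$ divide a modulus listed in $P_a$ or $P_b$. For each of these, inspect all $w$ leaves belonging to $c$. Any other $q\in\mathcal Q'$ can deviate from the default only at a leaf where it divides an invariant factor. There are $\tilde O(wh)$ such pairs, and (T3) lists them.

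All new tables are thus obtained in time $\tilde O(gnh)$. The old tables are rewritten over $\mathcal Q'$ within the same bound.

The $t$ rounds cost $\tilde O(n^{\tau-1+4/t}h)$ in total. Choose $\tau$ and $t$ with $\tau-\omega+4/t<\varepsilon$. There are polynomially many randomized steps, so whp all of them succeed. ∎

**Proof of Theorem 1.** Apply Theorem 9 to (2), where $h=O(N\log N)$. Every prime is clean, so the tables give the pairing in every characteristic.

The pivot of column $c$ for $q$ can differ from the rational pivot only if $q$ is listed in $P_{c-1}$ or $P_c$. By (8), these lists have $O(Nh)$ entries in total. We can therefore list all changed pairs, and the resulting changes to unpaired simplices, in time $\tilde O(N^2)$.

Replace simplex indices by entry times and discard empty bars. For each $q$, cancel bars that are both deleted and inserted, and discard $q$ if nothing remains. ∎

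Theorem 9 does not use sparsity. Through (2) it gives the rank profile matrix [12] of an arbitrary integer matrix modulo every prime. In that generality, an exponent below $\omega$ would also improve the computation of the rank of a dense matrix over $\mathbb F_2$.

## 5. Proof of Theorem 2

Here $\tilde O$ hides factors $N^{o(1)}$, and whp means with failure probability at most $N^{-C}$.

We work over a finite field $\mathbb F$ whose size is a sufficiently large polynomial in $N$. In positive characteristic, take an extension of the prime field. In characteristic zero, take a random prime of $O(\log N)$ bits. By Lemma 3, only the $\tilde O(N^2)$ primes dividing $\Delta_1\cdots\Delta_n$ can change a pivot set. Also, a fixed bilinear multiplication algorithm over $\mathbb Q$ works modulo all but finitely many primes. In both cases a field operation costs $\tilde O(1)$.

A $d$-simplex has $2^{d+1}-1$ faces, so $d=O(\log N)$. Hence the matrix $A$ of (2), of dimension $n=2N$, has $\tilde O(n)$ nonzero entries.

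The following fact is known [9, 13]. We include a proof.

**Lemma 10.** Let $B\in\mathbb F^{c\times c}$ be invertible, with $c\le n$. Choose a diagonal matrix $D$ and vectors $u,v$ uniformly at random. Let $K$ have columns $(DB)^jv$, and let $L$ have rows $u^{\mathsf T}(DB)^j$, for $0\le j<c$. Then $H=L(DB)K$ is a Hankel matrix. Whp it is invertible, and then
$$B^{-1}=KH^{-1}LD.$$

*Proof.* The entries of $H$ are $u^{\mathsf T}(DB)^{i+j+1}v$. Its determinant is a polynomial of degree $O(c^2)$ in the random entries. By the Schwartz–Zippel lemma, it suffices to show that this polynomial is nonzero. For that, we find an invertible $D$ over $\overline{\mathbb F}$ such that all eigenspaces of $DB$ are one-dimensional. Then $DB$ and its transpose have cyclic vectors $v$ and $u$.

The polynomial $f(e)=\det(B-\operatorname{diag}e)$ is nonzero and multilinear, hence squarefree. At points $e$ where the matrix has corank at least $2$, both $f$ and its gradient vanish. These points form a variety of codimension at least $2$, so the cone over it is not dense. Choose the diagonal of $D^{-1}$ outside this cone and the coordinate hyperplanes. Then $B-\mu D^{-1}$ has corank at most $1$ for every $\mu$, as required. ∎

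We process the columns of $A$ in blocks of $k$; the last block may be shorter. Suppose $P=P_c$ is known, and let $J=\{c+1,\dots,c+k\}$. The matrix $B=A[P,1..c]$ is invertible. It is also sparse, because it is a submatrix of the original $A$. Define, without computing it, the $n\times k$ matrix
$$S=A[:,J]-A[:,1..c]\,B^{-1}A[P,J].$$
The first $j$ columns of $S$ are independent, lie in $G_{c+j}$, and vanish on $P$. Their span therefore has $j$ pivots, all in $P_{c+j}\setminus P$. So its pivot set equals $P_{c+j}\setminus P$, and it remains to find the pivots of $S$.

**Lemma 11.** Let $R$ be a matrix with at most $2k$ rows that can be applied to a vector in time $\tilde O(n)$. Then $RS$ can be computed whp in time $\tilde O(n^2)$, plus two products of a $k\times n$ matrix by an $n\times k$ matrix. Outside these products, the memory used is $\tilde O(nk)$.

*Proof.* By Lemma 10,
$$RS=RA[:,J]-\big(RA[:,1..c]\,K\big)\big(H^{-1}LD\,A[P,J]\big).$$
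Generate the columns of $K$ one at a time, and apply $RA[:,1..c]$ to each. Generate the rows of $L$ one at a time, and multiply each by $DA[P,J]$. Compute the $2c-1$ entries that define $H$ in the same way. These are $O(n)$ steps of cost $\tilde O(n)$, and neither $K$ nor $L$ is stored. The term $RA[:,J]$ costs $\tilde O(nk)$.

A nonsingular Hankel system can be solved in time $\tilde O(n)$ [6]. So applying $H^{-1}$ to $k$ columns costs $\tilde O(nk)$. It remains to multiply the two bracketed matrices. ∎

**Locating the pivot rows.** Let $\Pi=P_{c+k}\setminus P$. These are the rows of $S$ that are independent of the rows above them. We find all of them by a simultaneous binary search.

Suppose $\{1,\dots,n\}$ is partitioned into intervals $I$ with known counts $k_I=|\Pi\cap I|$. Initially there is one interval, with count $k$. Halve every interval, leaving singletons as they are. For each piece $I'$ of an interval $I$, form the $k_I$ rows
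$$V_{I'}D_{I'}\,S[I',:].$$
Here $D_{I'}$ is random diagonal, and $V_{I'}=(\alpha_i^{\,j})_{0\le j<k_I,\ i\in I'}$ for fixed distinct $\alpha_i\in\mathbb F$.

Stack these blocks in order. The result is $RS$ for a matrix $R$ with at most $2k$ rows. Vandermonde matrices and their transposes can be applied in nearly linear time [17], so Lemma 11 applies.

We claim that whp the block of $I'$ contains exactly $k'=|\Pi\cap I'|$ pivot rows of $RS$. Let $U$ be the span of the rows of $S$ above $I'$. Modulo $U$, the rows in $I'$ span a space of dimension $k'\le k_I$. Let $Y$ be their $|I'|\times k'$ coordinate matrix in that space, and let $V'$ consist of the first $k'$ rows of $V_{I'}$.

All maximal minors of $V'$ are nonzero. By the Cauchy–Binet formula, $\det(V'D_{I'}Y)$ is a nonzero polynomial of degree $k'$ in the entries of $D_{I'}$. So whp the block spans the same space modulo $U$ as the rows in $I'$. By induction over the pieces, the earlier blocks span exactly $U$. This proves the claim.

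Elimination on $RS$, which has size at most $2k\times k$, therefore gives the counts for the finer partition. After $O(\log n)$ rounds we know $\Pi$.

Finally, apply Lemma 11 with $R$ selecting the rows in $\Pi$. Every nonzero vector in the column span of $S$ has its first nonzero entry in a row of $\Pi$. So elimination on the $k\times k$ matrix $S[\Pi,:]$ gives $P_{c+1},\dots,P_{c+k}$.

**Cost.** Over all blocks, the algorithm uses

- $\tilde O(n^3/k)$ operations,
- $\tilde O(n/k)$ products of a $k\times n$ matrix by an $n\times k$ matrix, and
- $\tilde O(n/k)$ eliminations on matrices of size at most $2k\times k$.

Take $k=\lceil n^\kappa\rceil$. Each product costs $O(n^{2+\varepsilon})$ by hypothesis. Each elimination costs $O(k^{\omega+\varepsilon})$ [12]. This is also $O(n^{2+\varepsilon})$, because $\kappa\omega\le\omega(\kappa,1,\kappa)\le2$. After adjusting $\varepsilon$, the total is $O(N^{3-\kappa+\varepsilon})$.

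With schoolbook multiplication and elimination, the total is $\tilde O(n^3/k+n^2k)$ and the memory is $\tilde O(nk)$. Taking $k=\lceil\sqrt n\rceil$ completes the proof of Theorem 2. ∎
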